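\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\def\le{\leqslant}
\def\ge{\geqslant}

\numberwithin{equation}{section}

\newtheorem{cor}{COROLLARY}[section]
\newtheorem{prop}[cor]{PROPOSITION}
\theoremstyle{definition}
\newtheorem{theorem}{THEOREM}

\begin{document}
\title{\bf Sifting Intervals Without Exceptional Characters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:}
We show unconditionally that a sieve of dimension one by primes $p\le z$,
with no bound on the number of classes removed, can delete a whole interval
of length $z^{1.135}$. We also exhibit infinite admissible sets which are,
at every large scale, nearly as dense as the primes.

\section{\bf Introduction}

Jacobsthal's problem asks for the longest interval which can be covered by
one residue class modulo each prime $p\le z$. Its length is expected to be
$z^{1+o(1)}$; see [MP]. The general problem of sifting an interval allows a
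set $\Omega_p$ of classes modulo $p$. Put $g(p)=|\Omega_p|/p$. We say that
the sieve has dimension $\kappa$ if $g(p)\le 1/2$ and
\begin{equation}\label{eq:1.1}
\sum_{p\le w}g(p)\log p=\kappa\log w+O(1)\qquad (2\le w\le z)\ .
\end{equation}
The quantity of interest is
\begin{equation}\label{eq:1.2}
S(y,z)=\bigl|\{1\le n\le y:\ n \bmod p\notin\Omega_p\
\text{for all}\ p\le z\}\bigr|\ .
\end{equation}
Such a problem has level of distribution $y^{1-\varepsilon}$. Hence the
general theory of the sieve [FI1] gives $S(z^s,z)>0$ for large $z$ when
$\kappa\le 1/2$, $s>1$, and also when $\kappa=1$, $s>2$.

For general sequences, Selberg's examples show that the exponent $2$ cannot
be lowered. Those examples are not intervals, and Selberg asked whether
intervals behave differently (see [G1], Section 1). Granville [G1] proved
that intervals do attain the bounds of the linear sieve if there are
infinitely many exceptional zeros. That hypothesis has now been refuted by
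OpenAI [O]; see also [G2]. The unconditional constructions, such as those of
[FGKMT] and [FKMPT], cover only intervals of length $z^{1+o(1)}$. We know of
no earlier example, in any fixed dimension, in which a larger power of $z$
is covered. Our first result supplies one.

\begin{theorem}
Let $\kappa>0$ and $1<s<2$ satisfy
\begin{equation}\label{eq:1.3}
\kappa\int_{1-1/s}^{1/2}\frac{du}{(2u)^{\kappa}(1-u)}>1\ .
\end{equation}
For every sufficiently large $z$ there is a sieve of dimension $\kappa$ with
$$S(z^s,z)=0\ .$$
The implied constant in \eqref{eq:1.1} depends only on $\kappa$.
\end{theorem}

For $\kappa=1$ the left side of \eqref{eq:1.3} equals $-\frac12\log(s-1)$.
It is always at least $\kappa\log(2/s)$. As $s\to1$, its limit exceeds
$\kappa/(2-2\kappa)$ if $\kappa<1$, and is infinite if $\kappa\ge 1$.
This gives the following

\begin{cor}
For large $z$, a sieve of dimension one can delete an interval of length
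$z^s$ whenever
$$s<1+e^{-2}=1.1353\ldots\ .$$
In every dimension $\kappa\ge 2/3$ some exponent $s>1$ is attained, and so is
every $s$ with $1<s<2e^{-1/\kappa}$.
\end{cor}

Thus the conjectured bound $z^{1+o(1)}$ in Jacobsthal's problem does not
extend to all linear sieves on an interval. We stress that Theorem 1 falls
short of answering Selberg's question. It does not reach the exponent $2$ in
dimension one. Moreover, it uses one prime in each dyadic interval and
removes many classes modulo that prime, so it gives no new bound when only
one class is removed.

Our second result does concern one class per prime. A set of integers is
admissible if it misses a residue class modulo every prime. The largest
admissible subset of $[1,x]$ is believed to have $(1+o(1))x/\log x$ elements,
although exceptional zeros would have doubled this for some $x$ [G1].
Hensley and Richards [HeR] found such subsets with more than $\pi(x)$
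elements, but their classes are chosen for a single value of $x$. An infinite
admissible set must miss the same classes at all scales. For classes chosen
at random, Mertens' formula predicts about $e^{-\gamma}x/\log x$ elements up
to $x$, where $e^{-\gamma}=0.561\ldots$, and we have not seen a better
constant in the literature.

\begin{theorem}
Let $\ell$ be an odd prime. Let $\mathcal A$ be the set of positive integers
$n$ such that every prime factor of $\ell n+1$ is $\equiv1\pmod \ell$, while
no prime factor of $n$ is $\equiv 0$ or $1\pmod\ell$. Then $\mathcal A$ is
admissible, and its counting function $A(x)$ satisfies
\begin{equation}\label{eq:1.4}
\liminf_{x\to\infty}\frac{A(x)}{x/\log x}\ge 1-C\,\frac{(\log \ell)^2}{\ell}
\end{equation}
with an absolute constant $C$.
\end{theorem}

\begin{cor}
For every $\varepsilon>0$ there is an infinite admissible set having at least
$(1-\varepsilon)\pi(x)$ elements up to $x$ for all large $x$.
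\end{cor}

If the belief just mentioned is correct, then the constant $1$ is best
possible. We do not prove that it is.

Several of the ingredients are known. The variance argument of Section 2 is
standard in metric approximation; see [Ha]. Making primes above $\sqrt y$
remove correlated intervals of classes is, as we recall it, the idea behind
the negative solution of Erd\H os's Problem 1202 in [B], where no condition
like \eqref{eq:1.1} is imposed. Under \eqref{eq:1.1} with $\kappa=1$, the
primes between $\sqrt y$ and $y$ have total density at most $\log 2+o(1)$,
which is too little to cover anything completely. The new step, in Section 3,
is to correlate each of them with all the sifting primes between about $y/p$
and $\sqrt y$ at once. As for Theorem 2, sifting by all primes outside the
class $1\pmod\ell$ is a familiar source of examples; see [GKM]. In Section 6
we dispose of terms having a large factor from a sparse set by a crude
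upper-bound sieve, as is done in [FI2].

\section{\bf Fractions with Prime Denominators}

Let $N$ be large, let $N^6\le Q\le 4^N$, and let $M=1$ or $2\le M\le 8^N$.
Denote by $\mathcal Q$ the set of primes in $(Q,2Q]$. Let $\mathcal M=\{1\}$
if $M=1$, and otherwise let $\mathcal M$ be the set of primes in $(M,2M]$.
Put $\lambda=N^5/MQ$ and
$$
F(\alpha)=\bigl|\{(m,q)\in\mathcal M\times\mathcal Q:\
\|mq\alpha\|<\lambda\}\bigr|\ ,
$$
where $\|\cdot\|$ is the distance to the nearest integer. By Chebyshev's
estimates, the mean value of $F$ on $\mathbb R/\mathbb Z$ is
\begin{equation}\label{eq:2.1}
F_0=2\lambda|\mathcal M||\mathcal Q|\gg N^3\ .
\end{equation}

The indicator function of $\|\alpha\|<\lambda$ has Fourier coefficients
$c(r)\ll\min(\lambda,1/|r|)$. Therefore
$$\sum_{t\ne0}|c(at)|^2\ll\lambda/a$$
for every positive integer $a$. Let $d,d'$ be positive integers with greatest
common divisor $e$. By Parseval's identity and Cauchy's inequality, the
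covariance of the events $\|d\alpha\|<\lambda$ and $\|d'\alpha\|<\lambda$ is
\begin{equation}\label{eq:2.2}
\sum_{t\neq0}c(td/e)\,c(td'/e)\ll\frac{\lambda e}{\sqrt{dd'}}\ .
\end{equation}
Take $d=mq$. It has at most two prime factors, so
$$
\sum_{m'\in\mathcal M}\sum_{q'\in\mathcal Q}(d,m'q')\le
\sum_{m'\in\mathcal M}(d,m')\sum_{q'\in\mathcal Q}(d,q')\ll MQ\ .
$$
Summing \eqref{eq:2.2}, we find that the variance of $F$ is $O(F_0)$. By
\eqref{eq:2.1}, $F$ vanishes on a set of measure $O(N^{-3})$.

If $F(\alpha)>0$, then $|m\alpha-b/q|<\lambda/Q$ for some $m\in\mathcal M$,
$q\in\mathcal Q$ and $b\in\mathbb Z$. If moreover $q\mid b$, then
$\|m\alpha\|<\lambda/Q$. The set of $\alpha$ for which this happens with some
$m\in\mathcal M$ has measure $O(M\lambda/Q)=O(N^{-7})$. We have proved

\begin{prop}\label{prop:2.1}
For all real $\alpha$ outside a set of measure $O(N^{-3})$ modulo one, there
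are a prime $q\in(Q,2Q]$, a number $m\in\mathcal M$ and an integer $b$ with
$q\nmid b$, such that
\begin{equation}\label{eq:2.3}
\Bigl|m\alpha-\frac bq\Bigr|<\frac{N^5}{MQ^2}\ .
\end{equation}
The implied constant is absolute.
\end{prop}

\section{\bf A Choice of the Sifting Primes}

Fix $\kappa$ and $s$ as in Theorem 1, and let $z$ be large. Let $N$ be the
least integer with $4^N\ge z^s$, and put
\begin{equation}\label{eq:3.1}
y=4^N,\quad \eta=N^{-5},\quad
D=\Bigl\lceil\frac{11\log N}{\log 2}\Bigr\rceil,\quad
H=\Bigl\lfloor\frac{\log z}{\log 2}\Bigr\rfloor-1\ .
\end{equation}
Thus $H=2N/s+O(1)$. For an integer $h$ we write
$$h^*=2N-h+D\ .$$
We call $h$ a \emph{large index} if $N+D\le h\le H$, and we call $j$ a
\emph{small index} if $H^*\le j\le N$. Since $1<s<2$, all of these indices
are $\asymp N$ and less than $2N$. If $h$ is large then $h^*$ is small.

We apply Proposition \ref{prop:2.1} once for each index, always to a multiple
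of one real number $\theta$. For a small index $j$ we take
$$Q=2^j,\qquad M=N^{10}y4^{-j},\qquad \alpha=4^j\theta\ ,$$
and for a large index $h$ we take
$$Q=2^h,\qquad M=1,\qquad\alpha=4^{h^*}\theta\ .$$
Multiplication by a positive integer preserves the measure on
$\mathbb R/\mathbb Z$. Hence the excluded values of $\theta$ have total
measure $O(N^{-2})$, and we fix a $\theta$ which is not excluded. For every
index $i$, small or large, this yields a prime $p_i\in(2^i,2^{i+1}]$ and an
integer $b_i$ not divisible by $p_i$. For small $j$ they satisfy
\begin{equation}\label{eq:3.2}
\Bigl|m_j4^j\theta-\frac{b_j}{p_j}\Bigr|<\frac\eta y
\end{equation}
with a positive integer $m_j$ such that $m_j4^j\le 2N^{10}y$. For large $h$
they satisfy
\begin{equation}\label{eq:3.3}
\Bigl|4^{h^*}\theta-\frac{b_h}{p_h}\Bigr|<N^54^{-h}\ .
\end{equation}

The approximation \eqref{eq:3.3} is close enough to be multiplied. Let $t$ be
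a positive multiple of $4^{h^*}$ with $t\le2N^{10}y$. Since
$4^{h+h^*}=4^Dy^2\ge N^{22}y^2$, we have
\begin{equation}\label{eq:3.4}
\Bigl|t\theta-\frac{t4^{-h^*}b_h}{p_h}\Bigr|
<\frac{2N^{15}y}{4^{h+h^*}}\le\frac\eta y\ .
\end{equation}
We use \eqref{eq:3.4} with $t=m_j4^j$ for each $j$ with $h^*\le j\le N$, and
compare the result with \eqref{eq:3.2}. We also use it with $t=y$. In that
case the numerator is $4^{N-h^*}b_h$, which is prime to $p_h$. Putting
$\beta=y\theta$, we obtain

\begin{prop}\label{prop:3.1}
There are a real number $\beta$, primes $p_i\in(2^i,2^{i+1}]$ for all small
and large indices $i$, and integers $b_j$, $a_h$, $a_{hj}$, with the following
properties. For small $j$ we have $p_j\nmid b_j$. For large $h$ we have
$p_h\nmid a_h$ and
\begin{equation}\label{eq:3.5}
\Bigl|\beta-\frac{a_h}{p_h}\Bigr|\le\frac\eta y\ ,
\end{equation}
\begin{equation}\label{eq:3.6}
\Bigl|\frac{b_j}{p_j}-\frac{a_{hj}}{p_h}\Bigr|\le\frac{2\eta}y
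\qquad(h^*\le j\le N)\ .
\end{equation}
\end{prop}

For $n\le y$, the class of $n$ modulo $p_h$ therefore nearly determines
$\beta n$ and the numbers $b_jn/p_j$, $h^*\le j\le N$, modulo one. Knowing the
latter, $p_h$ can avoid the integers already deleted by these $p_j$. Knowing
$\beta n$, the primes $p_h$ can share out the remaining integers with almost
no overlap.

\section{\bf Proof of Theorem 1.}

Put $c_i=\kappa/(i+2)$. We first cover $[1,y]$ using at most $c_ip_i$ classes
modulo each $p_i$. Condition \eqref{eq:1.1} will be arranged at the end.

For a small index $j$ put $\sigma_j=\kappa/(j+3)$ and
\begin{equation}\label{eq:4.1}
\Omega_{p_j}=\Bigl\{r\bmod p_j:\
\Bigl\|\frac{b_jr}{p_j}-\xi_j\Bigr\|\le\frac{\sigma_j}2+2\eta\Bigr\}\ ,
\end{equation}
where $\xi_j\in\mathbb R/\mathbb Z$ is still to be chosen. Since
$p_j\nmid b_j$ and $c_j-\sigma_j\gg N^{-2}$, this set has density at most
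$$\sigma_j+4\eta+1/p_j\le c_j\ ,$$
whatever $\xi_j$ may be. For a large index $h$ put
\begin{equation}\label{eq:4.2}
R_h=\Bigl\{r\bmod p_h:\ \Bigl\|\frac{a_{hj}r}{p_h}-\xi_j\Bigr\|>
\frac{\sigma_j}2\ \text{ for all }h^*\le j\le N\Bigr\}\ ,
\end{equation}
and let $\mu_h=|R_h|/p_h$.

Take the $\xi_j$ to be independent and uniformly distributed. Each class $r$
then lies in $R_h$ with probability
$$
v_h=\prod_{h^*\le j\le N}(1-\sigma_j)=(1+o(1))(h^*/N)^\kappa\ ,
$$
so $v_h$ is the expectation of $\mu_h$. Writing $h=2N(1-u)$, we have
$h^*/N=2u+o(1)$ uniformly, and $u$ runs from $1-1/s+o(1)$ to $1/2+o(1)$ in
steps of $1/2N$. Hence
\begin{equation}\label{eq:4.3}
\sum_h\frac{c_h}{v_h}=
\kappa\int_{1-1/s}^{1/2}\frac{du}{(2u)^\kappa(1-u)}+o(1)\ ,
\end{equation}
where $h$ runs over the large indices. The $v_h$ are bounded away from zero.
By \eqref{eq:1.3} there is therefore a $\delta=\delta(\kappa,s)\in(0,1)$ such
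that $\sum_h c_h/(v_h+\delta)\ge1$ for all large $z$. By convexity, the
expectation of $1/(\mu_h+\delta)$ is at least $1/(v_h+\delta)$. We may thus
fix the $\xi_j$ so that
\begin{equation}\label{eq:4.4}
W=\sum_h\frac{c_h}{\mu_h+\delta}\ge1\ .
\end{equation}

Next we divide $\mathbb R/\mathbb Z$ into $K=N^4$ arcs $J_k$ of equal length.
Let $J_k^+$ be the closed $\eta$-neighbourhood of $J_k$, and put
$$
R_{hk}=\{r\in R_h:\ a_hr/p_h\in J_k^+\}\ ,\qquad e_{hk}=|R_{hk}|/p_h\ .
$$
A point of the circle lies in at most two of the $J_k^+$, and it lies in two
only if it is within $\eta$ of one of the $K$ endpoints. Since $p_h\nmid a_h$,
it follows for large $z$ that
\begin{equation}\label{eq:4.5}
e_{hk}\le\frac2K\ ,\qquad
\sum_ke_{hk}\le\mu_h+K\Bigl(2\eta+\frac1{p_h}\Bigr)\le\mu_h+\frac\delta2\ .
\end{equation}

Assign each arc, independently of the others, to one large index, choosing
$h$ with probability $c_h/(W(\mu_h+\delta))$. Let $Z_h$ be the sum of
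$e_{hk}$ over the arcs $J_k$ assigned to $h$. By \eqref{eq:4.4} and
\eqref{eq:4.5}, the expectation of $Z_h$ is at most
$$
c_h\,\frac{\mu_h+\delta/2}{\mu_h+\delta}\le c_h\Bigl(1-\frac\delta4\Bigr)\ ,
$$
and its variance is at most $\sum_ke_{hk}^2\le4/K$. Since $c_h\gg1/N$,
Chebyshev's inequality shows that $Z_h>c_h$ with probability $O(N^{-2})$.
There are fewer than $2N$ large indices, so we can fix an assignment with
$Z_h\le c_h$ for all of them. We let $\Omega_{p_h}$ be the union of the sets
$R_{hk}$ over the arcs assigned to $h$. Its density is at most $c_h$.

Now let $1\le n\le y$, and suppose that $n$ lies in none of the sets
\eqref{eq:4.1}. The point $\beta n$ belongs to some arc $J_k$; let $h$ be the
index to which this arc is assigned. By \eqref{eq:3.5} we have
$a_hn/p_h\in J_k^+$. By \eqref{eq:3.6} we have, for $h^*\le j\le N$,
$$
\Bigl\|\frac{a_{hj}n}{p_h}-\xi_j\Bigr\|\ge
\Bigl\|\frac{b_jn}{p_j}-\xi_j\Bigr\|-2\eta>\frac{\sigma_j}2\ .
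$$
Hence the class of $n$ modulo $p_h$ lies in $R_{hk}\subset\Omega_{p_h}$. All
of $[1,y]$ is covered, and every prime used is at most $2^{H+1}\le z$.

It remains to secure \eqref{eq:1.1}. There is an $i_0=i_0(\kappa)$ such that,
for $i\ge i_0$ and $2^i<p\le2^{i+1}$, the number
$$\omega(p)=\Bigl\lfloor\frac{\kappa p\log2}{\log p}\Bigr\rfloor$$
satisfies $c_i\le\omega(p)/p\le1/2$. For each $i$ with $i_0\le i\le H$ which
is neither small nor large, choose any prime $p_i\in(2^i,2^{i+1}]$ and start
with $\Omega_{p_i}$ empty. Then enlarge every $\Omega_{p_i}$,
$i_0\le i\le H$, until it has exactly $\omega(p_i)$ elements. For all other
primes let $\Omega_p$ be empty. We obtain
$$g(p_i)\log p_i=\kappa\log2+O(i2^{-i})\ .$$
For $2\le w\le z$ the number of $p_i\le w$ is $\log w/\log2+O_\kappa(1)$, so
\eqref{eq:1.1} holds. Since $y\ge z^s$, Theorem 1 is proved.

\section{\bf A Lower Bound for $A(x)$}

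We turn to Theorem 2, and the notation of Sections 2--4 is no longer in
force. The prime $\ell$ is fixed and $x\to\infty$. Implied constants are
absolute unless marked otherwise, while the terms $o(1)$ may depend on $\ell$.
Put
\begin{equation}\label{eq:5.1}
z=x^{1/(3\log\ell)}\ ,\qquad
P=\prod_{\substack{p<z\\ p\equiv1\ (\ell)}}p\ ,\qquad
V=\prod_{p\mid P}\Bigl(1-\frac1p\Bigr)\ .
\end{equation}
Note that $z\le x^{1/3}$. Let $\mathcal M$ be the set of $m\le\sqrt z$ with
$m\mid P^\infty$. Every such $m$ is $\equiv1\pmod\ell$.

Let $S(x)$ be the number of pairs $(m,n)$ such that
$$
m\in\mathcal M,\quad 1\le n\le x,\quad (n,\ell P)=1,\quad
\ell n+1=mq\ \text{ with $q$ prime}.
$$
Let $T(x)$ be the number of these pairs for which $n$ has a prime factor
$r\ge z$ with $r\equiv1\pmod\ell$. In every pair we have
$q\equiv1\pmod\ell$, so a pair which is not counted by $T(x)$ has
$n\in\mathcal A$. If $n>z$ then $q>m$. In that case $q$ is the largest prime
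factor of $\ell n+1$, and $n$ determines the pair. At most $z^{3/2}$ pairs
have $n\le z$. Hence
\begin{equation}\label{eq:5.2}
A(x)\ge S(x)-T(x)-\sqrt x\ .
\end{equation}

Fix $m\in\mathcal M$, and put $Y=(\ell x+1)/m\ge x^{5/6}$. Its contribution
$S_m$ to $S(x)$ is obtained by sifting the numbers $n=(mq-1)/\ell$, for primes
$q\le Y$ with $q\equiv1\pmod\ell$, by the primes dividing $\ell P$. Let
$d\mid\ell P$. The condition $d\mid n$ means that $mq\equiv1\pmod{\ell d}$.
This is impossible if $(d,m)>1$, and otherwise it puts $q$ in one reduced
class modulo $\ell d$. The sieve density is thus $1/\ell$ at $\ell$, zero at
the primes dividing $m$, and $1/(p-1)$ at the other primes $p\mid P$.

We apply the fundamental lemma ([IK], Lemma 6.3) with level $x^{1/3}$. For
densities bounded by $1/(p-1)$ at odd primes, it evaluates the sifted count
with relative error $O(e^{-u})$, where $u=\log x^{1/3}/\log z=\log\ell$,
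apart from the sum of the remainders over $d\le x^{1/3}$. By the
Bombieri--Vinogradov theorem that sum is $O_\ell(Y(\log x)^{-3})$. Therefore
$$
S_m=\frac{{\rm li}(Y)}{\ell}\prod_{\substack{p\mid P\\ p\nmid m}}
\Bigl(1-\frac1{p-1}\Bigr)\Bigl\{1+O\Bigl(\frac1\ell\Bigr)\Bigr\}
+O_\ell\Bigl(\frac{x}{m(\log x)^3}\Bigr)\ .
$$
Here ${\rm li}(Y)\ge(1-o(1))\,\ell x/(m\log x)$ uniformly in $m$. The product
is at least
$$
V\prod_{p\mid P}\Bigl(1-\frac1{(p-1)^2}\Bigr)=V\{1+O(\ell^{-2})\}\ .
$$

To sum over $m$, note that the weights $V/m$, for $m\mid P^\infty$, add up
to one. Moreover,
$$
\sum_{m\mid P^\infty}\frac Vm\log m=\sum_{p\mid P}\frac{\log p}{p-1}
=(1+o(1))\frac{\log z}{\ell-1}\ .
$$
So the numbers $m>\sqrt z$ have total weight at most $(2+o(1))/(\ell-1)$.
These estimates yield

\begin{prop}\label{prop:5.1}
For $x$ sufficiently large in terms of $\ell$ we have
\begin{equation}\label{eq:5.3}
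S(x)\ge\Bigl\{1-O\Bigl(\frac1\ell\Bigr)\Bigr\}\frac x{\log x}\ .
\end{equation}
\end{prop}

\section{\bf Estimation of $T(x)$}

Here an upper bound of the right order is enough, because the primes
$r\equiv1\pmod\ell$ are sparse. Put $\psi(n)=n/\varphi(n)$. We use the
following form of Brun's bound ([HaR], Theorem 2.3). Let $a_1,a_2$ be positive
integers and $b_1,b_2$ integers with
$$E=a_1a_2|a_1b_2-a_2b_1|\ne0\ .$$
For $X\ge2$, the number of integers $0\le v\le X$ for which $a_1v+b_1$ and
$a_2v+b_2$ are both prime is
\begin{equation}\label{eq:6.1}
\ll\psi(E)^2X(\log X)^{-2}\ .
\end{equation}
(If some $(a_i,b_i)>1$, there is at most one such $v$.)

In a pair counted by $T(x)$ write $n=kr$. Then $k\le x/z$ and
$(k,\ell P)=1$. Fix $k$ and $m$, and note that $(\ell k,m)=1$. The
congruences $r\equiv1\pmod\ell$ and $\ell kr\equiv-1\pmod m$ put $r$ in one
class $r_0$ modulo $\ell m$, where $1\le r_0\le\ell m$. Thus both of the
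numbers
$$
r=\ell mv+r_0\ ,\qquad q=\ell^2kv+\frac{\ell kr_0+1}m
$$
are prime for some integer $v$ with $0\le v\le X=x/(\ell km)$. For these two
forms we have $E=\ell^4km$. Also $X\ge\sqrt z/\ell\ge z^{1/3}$ for large $x$.
Hence \eqref{eq:6.1} gives
$$
T(x)\ll\frac x{\ell(\log z)^2}\sum_{m\mid P^\infty}\frac{\psi(m)^2}m
\sum_{\substack{k\le x\\ (k,P)=1}}\frac{\psi(k)^2}k\ .
$$
We bound each sum by its Euler product, whose factors are
$$1+\frac{\psi(p)^2}{p-1}=\Bigl(1-\frac1p\Bigr)^{-1}\{1+O(p^{-2})\}\ .$$
The sum over $m$ is then $O(1/V)$. By Mertens' formula the sum over $k$ is
$O(V\log x)$. Inserting the value of $z$ from \eqref{eq:5.1}, we arrive at

\begin{prop}\label{prop:6.1}
For $x$ sufficiently large in terms of $\ell$ we have
\begin{equation}\label{eq:6.2}
T(x)\ll\frac{(\log\ell)^2}\ell\,\frac x{\log x}\ .
\end{equation}
\end{prop}

\section{\bf Proof of Theorem 2.}

If $p=\ell$ or $p\equiv1\pmod\ell$, then no element of $\mathcal A$ is
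divisible by $p$. For every other prime $p$, no element of $\mathcal A$ lies
in the class given by $\ell n\equiv-1\pmod p$. Thus $\mathcal A$ is
admissible. Inserting \eqref{eq:5.3} and \eqref{eq:6.2} into \eqref{eq:5.2}
gives \eqref{eq:1.4}, and Theorem 2 follows.

\end{document}
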